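\documentclass[twoside,12pt,leqno]{article}
\usepackage[top=28mm,bottom=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\sO}{\mathcal O}
\newcommand{\sM}{\mathcal M}
\newcommand{\sS}{\mathcal S}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\sF}{\mathcal F}
\newcommand{\sY}{\mathcal Y}
\newcommand{\sT}{\mathcal T}
\newcommand{\bq}{\mathbf q}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
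\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}

\title{All torsion-free Godeaux surfaces\\ have unobstructed canonical models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the obstruction space vanishes for the canonical model of every numerical Godeaux surface with trivial torsion group. The moduli stack of these surfaces is smooth and irreducible of dimension 8. To each surface, whatever the base scheme of its bicanonical pencil, we attach a line in an intersection of four quadrics. We show that this line is always a smooth point of the relative Fano scheme, and that the map from surfaces to lines is smooth. This extends a theorem of Schreyer and Stenger from the general member of one family to all torsion-free surfaces.
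\end{abstract}

\tableofcontents

\section*{Introduction}

A numerical Godeaux surface is a minimal complex surface of general type with $p_g=q=0$ and $K^2=1$. Its torsion group is cyclic of order at most 5 (\cite{Mi}, \cite{Re}). Reid (\cite{Re}) found all surfaces with torsion of order $3$, $4$ or $5$, and Dias and Rito (\cite{DR}) found those with torsion of order $2$. Torsion-free examples are due to Barlow (\cite{Ba}), Craighero and Gattazzo (\cite{CG}), and Lee and Park (\cite{LP}). The first two lie on 8-dimensional components of the moduli space (\cite{CL}, \cite{CP}).

The work closest to ours is that of Schreyer and Stenger (\cite{SS1}, \cite{SS2}). They assume that $|2K|$ has four distinct base points and build the canonical ring in two steps: they choose a line in a complete intersection $Q\subset\PP^{11}$ of four quadrics, and then solve a linear system. Their main theorem says that a \emph{general} line is a smooth point of the Fano scheme $F_1(Q)$ and has a 4-dimensional solution space. This gives a locally complete 8-dimensional family of simply connected surfaces. Special lines and non-reduced base schemes are not covered, and either could be a source of obstructed surfaces or of further components. We show that neither is.

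\begin{maintheorem}
Let $X$ be the canonical model of any numerical Godeaux surface with trivial torsion group. Then
\[\dim\Ext^1(\Omega_X,\sO_X)=8\quad\text{and}\quad\Ext^2(\Omega_X,\sO_X)=0.\]
The moduli stack of these surfaces is smooth and irreducible of dimension $8$.
\end{maintheorem}

In particular $H^2(X,\sT_X)=0$ whenever $X$ is smooth. The more precise Theorem \ref{main} is the counterpart of the theorem of Schreyer and Stenger with no generality assumption on the line and no assumption on the base scheme.

The four quadrics, the line and the division into a quadratic and a linear step are ideas of \cite{SS1}. The description of the bicanonical curves is taken from Catanese and Pignatelli (\cite{CP}). We replace the free resolution of the canonical ring by residues along the base scheme, and we use no computer calculations.

In Section \ref{prelim} we show that the base scheme is always $\Spec\CC[e]/(f)$ for a quartic polynomial $f$. In Section \ref{quadrics} we attach four quadrics to every $f$. They define $Q$ when $f$ is separable.

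In Section \ref{curves} we map the moduli space of genus 4 curves with a cube root of the canonical bundle to these quadrics. Theorem \ref{structure} determines the kernel and the cokernel of the differential. The cokernel is the structure sheaf of an explicit scheme $\Sigma$.

In Section \ref{fano} we study the lines which can come from a torsion-free surface. We show that $\Sigma$ imposes independent linear conditions along such a line, and that the line is a smooth point of the relative Fano scheme. Section \ref{moduli} combines these results.

\section{Preliminaries}\label{prelim}

We work over $\CC$ and fix some notation.
\begin{itemize}
\item $X$ is the canonical model of a torsion-free numerical Godeaux surface, and $\sM$ is the moduli stack of such $X$;
\item $R=\bigoplus R_n$ is the canonical ring, and $x_0,x_1$ is a basis of $R_2$;
\item $Z=V(x_0,x_1)\subset X$ is the bicanonical base scheme;
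\item $B_n$ is the space of forms of degree $n$ in $t=(t_0,t_1)$.
\end{itemize}
By Riemann--Roch and \cite{BW},
\begin{equation}\label{RR}
\dim\Ext^1(\Omega_X,\sO_X)-\dim\Ext^2(\Omega_X,\sO_X)=10\chi(\sO_X)-2K_X^2=8 .
\end{equation}
So $\sM$ has dimension at least 8 at each point.

The pencil $|2K_X|$ has no fixed curve on the canonical model (\cite[Lemma 6]{Mi}), so $Z$ has length 4. For $t\in\CC^2\setminus0$ let $C_t=V(t_0x_1-t_1x_0)$ and $L=\sO_{C_t}(K_X)$. Adjunction gives an isomorphism $L^3\cong\omega_{C_t}$, and $H^0(L)=0$. On $C_t$ we have $x_i=t_ix$ for a section $x$ of $L^2$ with zero scheme $Z$.

We call a curve of arithmetic genus 4 \emph{hyperelliptic} if it is a double cover $Y^2=F$ of $\PP^1$, where $F$ is any binary form of degree 10. Its canonical image is then a twisted cubic. A curve is \emph{good} if it is hyperelliptic or a complete intersection of type $(2,3)$ in $\PP^3$. The hypothesis on the torsion enters only through the next result.

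\begin{theorem}[{\cite[Lemma 1.10]{CP}, see also \cite[Section 2]{SS2}}]\label{CP}
Every $C_t$ is good, and the general one is a complete intersection.
\end{theorem}

\begin{lemma}\label{good}
Good curves form a smooth stack of dimension $9$. The hyperelliptic ones form a smooth irreducible closed substack of codimension $2$.
\end{lemma}
\begin{proof}
Good curves are local complete intersections, hence unobstructed, and the hyperelliptic ones depend on $11-4$ parameters. It remains to see that a small deformation $C$ of a hyperelliptic curve is good. The canonical ring of $C$ is Gorenstein, with Hilbert function $(1,2,2,1)$ modulo two general linear forms. If the canonical image lies on only one quadric, this ring is generated in degree 1 and $C$ is a complete intersection. Suppose it lies on two. They are close to quadrics through a twisted cubic, so they are coprime. Hence all products of three linear forms vanish in the Artinian reduction, and by duality so do all products of two. So the image lies on three quadrics close to the net of a twisted cubic. It is therefore a twisted cubic, doubly covered by $C$.
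\end{proof}

For an effective Cartier divisor $Z$ on a good curve $C$, let $\Res$ denote the maps $H^0(\omega_C(nZ)/\omega_C)\to H^1(\omega_C)=\CC$. They vanish on global sections of $\omega_C(nZ)$. If $\eta$ generates $\omega_C(Z)$ along $Z$, then $\Res(hh'\eta)$ is a perfect pairing on $\sO_Z$.

\begin{proposition}\label{curvilinear}
The algebra $\sO_Z$ is generated by one element.
\end{proposition}
\begin{proof}
Otherwise $\sO_Z\cong\CC[u,v]/(u^2,v^2)$, since it is Gorenstein of length 4. As $H^0(L)=0$, the space $R_3$ restricts isomorphically to $Z$. Choose $y_*\in R_3$ not vanishing on $Z$, and lift $u,v,uv$ to functions $u,v,w\in R_3/y_*$. The ideal of $Z$ in $\PP^3$ is locally generated by $u^2$, $v^2$ and $w-uv$. On $C_t$, modulo the maximal ideal times $x$, these three functions are $\ell_1(t)x$, $\ell_2(t)x$, $\ell_3(t)x$ with $\ell_i\in B_1$. We have
\[w^3\equiv uv\bigl(u^2v^2+3(w-uv)^2\bigr)\pmod{x^3}.\]
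So $\Res(w^3y_*^3/x^3)=0$ gives $\ell_1\ell_2+3\ell_3^2=0$. Hence the $\ell_i$ have a common zero $t$, and the canonical map of $C_t$ is not an embedding. Then $C_t$ is hyperelliptic and $Z$ embeds into a twisted cubic, a contradiction.
\end{proof}

\section{Four quadrics for every quartic polynomial}\label{quadrics}

Let $f$ be a monic quartic, $A=\CC[e]/(f)$, and $\tau\colon A\to\CC$ the coefficient of $e^3$. For a root $p$ put $f_p=f/(e-p)$. The splitting algebra $\widehat A$ is the quotient of $\CC[e_0,\dots,e_3]$ by the relations $f=\prod(e-e_i)$. It contains
\[A=\CC[e_0],\qquad N=\CC[e_0,e_1],\qquad E=\CC[e_0+e_1,e_0e_1],\]
of dimensions $4$, $12$ and $6$. All these spaces form vector bundles over the space $\mathbb A^4$ of monic quartics. So \emph{polynomial identities may be checked for separable $f$}.

For $h\in A$ and $a\in N$ we write $h_i=h(e_i)$, $a_{ij}=a(e_i,e_j)$ and $\bar a=a_{10}$. Wherever the denominator is invertible we put $b_{ij}=b(e_i,e_j)=a_{ij}/(e_i-e_j)$. Let $\partial_{ij}$ be the divided difference in $e_i,e_j$, and let $\partial=\partial_{01}\colon N\to E$. Let $T\colon N\to A$ be the coefficient of $e_1^2$ in the $A$-basis $1,e_1,e_1^2$. If $i,j,k,l$ denote the four indices in some order, then
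\[T(a)_i=\sum_{j\ne i}\frac{a_{ij}}{(e_j-e_k)(e_j-e_l)} .\]
There is a unique functional $\tau_E$ on $E$ with $\tau T=\tau_E\partial$. The functionals $\tau$, $\tau T$ and $\tau_E$ give perfect pairings on $A$, $N$ and $E$. Our four quadrics are the components of
\begin{equation}\label{q}
\bq(a)=T(a_{12}a_{13})\in A,\qquad \bq(a)_l=\sum_{i\neq l}b_{ij}b_{ik}.
\end{equation}
Let $Q_f\subset N$ be their zero scheme, and let $\sQ\to\mathbb A^4$ be the family of all $Q_f$. For separable $f$, a rescaling of the twelve variables $b_{ij}$ identifies $Q_f$ with the cone over the irreducible variety $Q$ of \cite[Section 3]{SS1}.

Embed $Z=\Spec A$ in $\PP^3=\Proj\Sym A$. Its ideal $I_Z$ is generated by the six quadrics in $I=\ker(\Sym^2A\to A)$. For $r\in E$ let $q_r\in I$ be the symmetric tensor $\frac12(e-e')^2r(e,e')\in A\otimes A$. Then $r\mapsto q_r$ is injective, so $E\cong I$.

A linear map $\chi\colon I\to A$ corresponds by $\tau_E$ to an element of $E\otimes A$. Let $[\chi]\in\widehat A$ be its image under $e\mapsto e_2$. In the same way $\tau$ identifies $\Gamma\in\End A$ with an element $\Gamma(e,e')\in A\otimes A$, where $e$ belongs to the source.

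\begin{lemma}\label{dictionary}
\begin{enumerate}
\item[(a)] The rule $a(q_r)=T(ar)$ identifies $N$ with the normal space $\Hom(I_Z,\sO_Z)\subset\Hom(I,A)$.
\item[(b)] For $a\in N$, $\Gamma\in\End A$, $o\in A$ and $\phi\in I^\vee=E$,
\[[a]=0,\qquad[\Gamma\circ a]=\partial(a_{01}\Gamma_{02}),\qquad[o\phi]=o_2\phi .\]
\item[(c)] For each $c\in A$ there is a cubic $G_c\in H^0(I_Z^2(3))$ whose class in $\Sym^2(I_Z/I_Z^2)$ satisfies $\tau(G_c(a,a))=\tau(c\,\bq(a))$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map in (a) is injective, because $E$ generates $N$ over $A$. Since $Z$ is a local complete intersection, the normal spaces form a bundle of rank 12 and the schemes $V(I_Z^2)$ form a flat family. So we may take $f$ separable, with idempotents $y_i\in A$. Then $a(y_iy_j)$ is supported at $e_i$ and $e_j$, and has the value $-b_{ij}/f'(e_j)$ at $e_i$. This proves (a) and $[a]=0$. The other formulas in (b) follow from $\tau T=\tau_E\partial$. For (c) take
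\[G_c=\sum_l\frac{c_l}{f'(e_l)}\,f_{e_i}f_{e_j}f_{e_k}\in\Sym^3A.\]
This is a third divided difference, so it depends polynomially on $f$. Its value follows from $f_{e_i}=f'(e_i)y_i$.
\end{proof}

\begin{notation}\label{stars}
The points of $\Spec E$ are the quadratic factors $(e-p)(e-p')$ of $f$. We call them \emph{edges} $\{p,p'\}$. The \emph{star} of a root $p$ is the subscheme $\Spec\CC[u]/(f_p)$ of edges $\{u,p\}$. The \emph{column} of $a\in N$ at $p$ is $a(u,p)\in\CC[u]/(f_p)$. We define $\Sigma(a)\subset\Spec E$ by the ideal $\partial(aN)=(\partial a,\,a+\bar a)$.
\end{notation}

We will use three elementary facts.
\begin{enumerate}
\item[(E1)] Under $I\cong E\cong E^\vee$, evaluation at $\{p,p'\}$ corresponds to the quadric $-f_pf_{p'}$. This identity holds universally, so the three-dimensional space of functionals on the star of $p$ consists of quadrics divisible by $f_p$.
\item[(E2)] A subscheme of $\Spec E$ which meets every star in length $\le k$ has length $\le2k$. Indeed, $N$ is free of rank 2 over $E$, and the stars are the fibers of $\Spec N\to\Spec A$.
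\item[(E3)] The elements $\partial_{23}h_2$ with $h\in A$ span $\langle1,e_0+e_1,e_0e_1\rangle$. These are the affine linear functions for an embedding $\Spec E\subset\mathbb A^2$.
\end{enumerate}

\begin{notation}[Coordinates]\label{coords}
We write out \eqref{q} for inseparable $f$, after an affine change of $e$. Subscripts in this list denote Taylor coefficients.

\smallskip\noindent\emph{Type $(2,1,1)$}: $f=e^2(e-p)(e-p')$. With $\epsilon^2=0$ put $w=a(\epsilon,-\epsilon)$, $u=b(\epsilon,p)$, $v=b(p,\epsilon)$ and $c=b(p,p')$. A prime exchanges $p$ and $p'$. The quadrics are
\begin{align*}
q_1&=u_0u_0'+cv_0+c'v_0', & q_3&=v_0^2+w_0u_1+w_1u_0,\\
q_2&=u_0u_1'+u_1u_0'+cv_1+c'v_1', & q_4&=v_0'^2+w_0u_1'+w_1u_0'.
\end{align*}
The columns are $(w_0,v_0,v_0')$, $(u_0,u_1,c')$ and $(u_0',u_1',c)$.

\smallskip\noindent\emph{Type $(2,2)$}: $f=e^2(e-1)^2$. Put $w=a(\epsilon,-\epsilon)$ and $u=b(\epsilon,1+\epsilon')=\sum u_{ij}\epsilon^i\epsilon'^j$. A prime exchanges the two roots. The quadrics are
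\[q_1=u_{00}'^2+w_0u_{10}+w_1u_{00},\qquad q_2=2u_{00}'u_{10}'+w_0u_{11}+w_1u_{01}\]
and $q_1',q_2'$. The columns are $(w_0,u_{00}',u_{10}')$ and $(w_0',u_{00},u_{10})$.

\smallskip\noindent\emph{Type $(3,1)$}: $f=e^3(e-1)$. With $u^3=u^2+uv+v^2=0$ put $a(u,v)=\alpha(u)+\beta(u)v$, $\kappa=b(u,1)$ and $\delta=b(1,u)$. The quadrics are
\begin{align*}
q_1&=\delta_0^2+\kappa_0(\alpha_1-\beta_0)+\kappa_1\alpha_0,\\
q_2&=\delta_0\delta_1+\kappa_0\alpha_2+\kappa_1\alpha_1+\kappa_2\alpha_0,\\
q_3&=\delta_1^2-\delta_0\delta_2+\kappa_0\beta_2+\kappa_1\beta_1+\kappa_2\beta_0,\\
q_4&=\alpha_0(2\alpha_2-\beta_1)+\alpha_1^2-\alpha_1\beta_0+\beta_0^2 .
\end{align*}
The columns are $(\alpha_0,\alpha_1,\delta_0)$ and $(\kappa_0,\kappa_1,\kappa_2)$.

\smallskip\noindent\emph{Type $(4)$}: $f=e^4$. Put $a=\alpha(e_0)+\beta(e_0)e_1+\gamma(e_0)e_1^2$. We have $\tau(e^n\bq(a))=-\tau T(e_1^na_{02}a_{03})$. Up to sign these four numbers are the values of $\tau$ on
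\begin{gather*}
e\alpha^2-e^2\alpha\beta+e^3(\beta^2-\alpha\gamma),\qquad \alpha^2-e^2\alpha\gamma+e^3\beta\gamma,\\
\alpha\beta-e\alpha\gamma+e^3\gamma^2,\qquad \alpha\gamma-\beta^2+e\beta\gamma-e^2\gamma^2 .
\end{gather*}
So the quadrics are
\begin{align*}
q_1&=\alpha_0(2\alpha_2-\beta_1-\gamma_0)+\alpha_1^2-\alpha_1\beta_0+\beta_0^2,\\
q_2&=\alpha_0(2\alpha_3-\gamma_1)+2\alpha_1\alpha_2+(\beta_0-\alpha_1)\gamma_0,\\
q_3&=\alpha_0(\beta_3-\gamma_2)+\alpha_1(\beta_2-\gamma_1)+\beta_0\alpha_3+\alpha_2(\beta_1-\gamma_0)+\gamma_0^2,\\
q_4&=\alpha_0\gamma_3+(\alpha_1+\beta_0)\gamma_2-2\beta_0\beta_3\\
&\qquad+\gamma_0\alpha_3+(\gamma_0-2\beta_1)\beta_2+(\alpha_2+\beta_1-2\gamma_0)\gamma_1 .
\end{align*}
The column is $(\alpha_0,\alpha_1,\alpha_2)$. In the last two types, $\{0,0\}\in\Sigma(a)$ means $\alpha_0=\alpha_1-\beta_0=0$.
\end{notation}

\begin{lemma}\label{dimQ}
Every $Q_f$ has dimension $8$. The locus where $\Sigma(a)\ne\emptyset$ has codimension at least $2$ in $\sQ$.
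\end{lemma}
\begin{proof}
Let $f=e^4$. Where $\alpha_0\neq0$ we solve for $\beta_1,\gamma_1,\gamma_2,\gamma_3$ and get dimension 8. Where $\alpha_0=0\ne\alpha_1$ we solve for $\beta_0,\alpha_2,\beta_2,\beta_3$ and get dimension 7. Where $\alpha_0=\alpha_1=0$ we have $\beta_0=0$, and two coprime quadrics in nine variables remain. Every $f$ degenerates to $e^4$ by scaling. So $\dim Q_f=8$ for all $f$, and $\Sigma(a)\neq\emptyset$ only in dimension $\le7$. For separable $f$ this improves to $6$: the quadrics form a regular sequence modulo $b_{01},b_{10}$, since modulo $b_{23},b_{32}$ as well they are coprime monomials.
\end{proof}

For $k=1,2,3$ put $r_k=e_0e_k+e_je_l$, and define
\[m^{(n)}=\frac{r_2^n\,a_{02}a_{13}-r_3^n\,a_{03}a_{12}}{(e_0-e_1)(e_2-e_3)}\in E\qquad(n=0,1).\]

\begin{lemma}\label{kernel}
Let $a\in Q_f$. Assume that $a\colon I\to A$ is onto and that no column of $a$ vanishes. Then $m\mapsto T(\bar am)$ maps $E$ onto $A$, and its kernel has the basis $m^{(0)},m^{(1)}$.
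\end{lemma}
\begin{proof}
The transposes of $r\mapsto T(ar)$ and $m\mapsto T(\bar am)$ are $h\mapsto\partial(h_0a)$ and $h\mapsto-\partial(h_1a)$. Suppose $\partial(h_1a)=0$ with $h\neq0$. If $h$ is a unit, division by $h_0h_1$ shows that $a$ is not onto. Otherwise $h$ is a unit times $v$, where $f=vw$ and $1\le\deg v\le3$. The Leibniz rule gives $a\cdot\partial v_0\equiv0$ modulo $v_0$. Now $N/(v_0)=(A/(v))[e_1]/(w_1\partial v_0)$. Hence $a$ is a multiple of $w_1$ modulo $v_0$. If $\deg v=3$, a column vanishes. If $\deg v=1$, then $T(ar)\equiv0$ modulo $v$. If $\deg v=2$, then $T(ar)$ modulo $v$ depends only on the value of $r$ at the edge $v$. In the last two cases $a$ is not onto. This proves the first claim.

Let $f$ be separable. For cyclic permutations $(j,k,l)$ of $(1,2,3)$ put $\xi_k=r_k^n(r_j-r_l)$. Then $\xi_1+\xi_2+\xi_3=0$, and
\[(e_0-e_j)(e_k-e_l)\,m^{(n)}_{0j}=\xi_kb_{0k}b_{jl}+\xi_lb_{0l}b_{jk}.\]
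By \eqref{q}, $T(\bar am^{(n)})_0$ is a multiple of
\[\sum_k\xi_kb_{0k}(b_{j0}b_{jl}+b_{l0}b_{lj})=-b_{01}b_{02}b_{03}\sum_k\xi_k=0.\]
So on the irreducible variety $Q_f$, the vector $m^{(0)}\wedge m^{(1)}$ is proportional to the vector $\Pi\in\bigwedge^2E$ of maximal minors of $m\mapsto T(\bar am)$. For both vectors, the coordinate at the pair of edges $01,23$ is a non-zero constant times $b_{02}b_{21}b_{13}b_{30}-b_{20}b_{12}b_{31}b_{03}$. This does not vanish identically on $Q_f$. Hence the ratio is a function of $f$ with no zeros or poles off the discriminant.

Give the $e_i$ weight 1 and $a$ weight 0. Homogeneous bases of $E$ and $A$ have total weights 12 and 6, and $T$ lowers weights by 2. So $\Pi$ has weight $12-6-8=-2$, as does $m^{(0)}\wedge m^{(1)}$. The ratio has weight 0 and is therefore a non-zero constant. By Lemma \ref{dimQ} the separable locus is dense in $\sQ$, so these identities hold for all $f$.
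\end{proof}

\section{A structure theorem for bicanonical curves}\label{curves}

\begin{definition}
A \emph{framed curve} consists of
\begin{itemize}
\item a good curve $C$, a line bundle $L$ with $H^0(L)=0$, and an isomorphism $L^3\cong\omega_C$;
\item a section $x$ of $L^2$ with finite zero scheme $Z$, and a generator $e$ of the algebra $\sO_Z=A=\CC[e]/(f)$;
\item a section $y_*$ of $L^3$ without zeros on $Z$, and a generator $\sigma$ of $L^2|_Z$ such that $\Res(hy_*^3/\sigma^2x)=\tau(h)$ for all $h\in A$.
\end{itemize}
\end{definition}

By Riemann--Roch, $H^0(L^2)=\CC x$, the space $H^0(L^3)$ restricts isomorphically to $Z$, and $H^0(L^4)$ restricts surjectively with kernel $\CC x^2$. The choices of $L$ and $\sigma$ are \'etale, and $x,e,y_*$ contribute $1+4+4$ parameters. An automorphism of a framed curve fixes $H^0(\omega_C)$ and $x$, so it is trivial. By Lemma \ref{good}, framed curves form a smooth algebraic space $\sS$ of dimension 18, in which the hyperelliptic locus $\mathcal H$ is smooth of codimension 2.

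We now define functions $a$, $o$, $g$ on $\sS$. Extend $\sigma$ to the completion of $C$ along $Z$, and put $s=x/\sigma$. For $h\in A$ let $y(h)\in H^0(L^3)/y_*$ be the function restricting to $h$. The completed ring is free over $\CC[[s]]$ on $y(A)$, so
\[y(h)y(h')=y(hh')+\sum_{n\ge1}s^ny(\mu_n(h,h')).\]
Since $\mu_n(1,h)=0$, we may regard $\mu_n$ as a map $I\to A$. Put
\[a=\mu_1\in N,\qquad o=(\sigma^3/y_*^2)|_Z\in A^*,\qquad\rho_n(\varphi)=\Res\bigl(\varphi\,s^{-n-1}y_*^3/\sigma^3\bigr).\]
Then $\rho_0=\tau$. For every cubic $G$ we have $\rho_2(G(y))=0$, since this is the residue of a global section of $\omega_C(3Z)$. Lemma \ref{dictionary}(c) gives $\bq(a)=0$.

Replacing $\sigma$ by $(1+sy(u))\sigma$ changes $\rho_1(y(h))$ by $-\tau(uh)$. So the condition $\rho_1(y(A))=0$ determines $\sigma$ modulo $s^2$, and we impose it. The cubics $hq$ with $h\in A$ and $q\in I$ then give
\[\tau(h\mu_2(q))=-\tau\bigl(\mu_1(h,\mu_1(q))\bigr).\]
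Thus $\mu_2$ is a polynomial function of $(f,a)$. Associativity expresses the Hochschild coboundary of $\mu_3$ in terms of $\mu_1$ and $\mu_2$, and the cocycles form the subbundle $N\subset\Hom(I,A)$. Since $[N]=0$, the element $\theta=[\mu_3]$ is also a polynomial function of $(f,a)$.

Choose a linear lift $z\colon A\to H^0(L^4)\sigma/y_*^2$, and let $\Gamma\in\End A$ be the coefficient of $s^2$ in its expansion. For $q\in I$ we have
\begin{equation}\label{deg6}
q(y)=s\,z(a(q))+\phi(q)\,x^3/y_*^2
\end{equation}
with $\phi\in I^\vee=E$. Hence $\mu_3=\Gamma\circ a+o\phi$, and by Lemma \ref{dictionary}(b)
\begin{equation}\label{theta}
\theta=\partial(a_{01}\Gamma_{02})+o_2\phi .
\end{equation}
Put $g=\partial_{23}(\Gamma_{02}/o_2)$. By (E3), $\Gamma\mapsto g$ maps $\End A$ onto $A\oplus Ae_1=\ker T$. Its kernel has dimension 8, so it is spanned by the multiplication operators and the maps with image in $\CC o$. These are exactly the changes of $\Gamma$ caused by the remaining choices of $\sigma$ and $z$. So $g$ is well defined. Dividing \eqref{theta} by $o_2$ and applying $\partial_{23}$ we get
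\begin{equation}\label{Phi}
\Phi(f,a,o,g):=\partial(ag)-\partial_{23}(\theta/o_2)=0\quad\text{in }E.
\end{equation}
These six equations are affine linear in $g$.

\begin{lemma}\label{pointwise}
For every framed curve the following hold.
\begin{enumerate}
\item[(A1)] No column of $a$ vanishes.
\item[(A2)] $\Sigma(a)$ meets each star in length at most $1$.
\end{enumerate}
Moreover $\phi$ is a unit on $\Sigma(a)$. If $C$ is a complete intersection, then $a\colon I\to A$ is onto.
\end{lemma}
\begin{proof}
By \eqref{deg6}, $P=\ker(a\colon I\to A)$ consists of the quadrics which restrict to multiples of $x^3$. For a complete intersection this gives $\dim P\le2$, so $a$ is onto.

We claim that $P$ contains no pencil $\langle ll_1,ll_2\rangle$ with a common linear factor. We may assume that $ll_1$ vanishes on $C$. A twisted cubic lies on no such quadric, so $C$ is a complete intersection. Then $ll_2$ is a non-zero multiple of $x^3$. So $l$ is not a zero divisor, and $l_1=0$. This proves the claim, and (A2) follows by (E1).

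If the column at $p$ vanishes, then $a\in(e_1-p)N$. The elements $r\in E$ which correspond to functionals on the star of $p$ satisfy $(e_0-p)(e_1-p)r=0$. For these $r$ we get $T(ar)\in\CC f_p$. So a pencil of them lies in $P$, again contradicting the claim.

Let $q=f_pf_{p'}$ for an edge in $\Sigma(a)$. Then $q\in P$. If $\phi(q)=0$, then $q$ vanishes on $C$, so $C$ is the intersection of $q$ with a cubic. As $Z$ is Cartier on $C$, the quadric $q$ is a minimal generator of $I_Z$ at every point of $Z$. But $[N]=0$ says that every normal vector sends $q$ to a function vanishing at the roots of $f/(e-p)(e-p')$. This is a contradiction.
\end{proof}

\begin{lemma}\label{mono}
The map $(f,a,o,g)$ is injective on $\sS\setminus\mathcal H$, both on points and on tangent vectors.
\end{lemma}
\begin{proof}
Take two framed curves over $\CC$ or $\CC[\varepsilon]/(\varepsilon^2)$ with the same invariants. We may arrange $\Gamma=\Gamma'$. Then \eqref{theta} gives $\phi=\phi'$, so $\mu_n=\mu_n'$ for $n\le3$. Thus $4Z\subset C$ and $4Z\subset C'$ are the same subscheme of $\PP^3$, with the same function $s$. A cubic through $4Z$ restricts to an element of $x^4H^0(L)=0$ on either curve. Hence $C=C'$, and $L\cong\omega_C(-Z)\cong L'$. We choose this isomorphism compatibly with the cubes. Then $x'=\lambda x$, $\sigma'=\lambda\sigma$ and $y_*'=\nu y_*$ for scalars $\lambda,\nu$. The condition on $\sigma$ gives $\lambda^3=\nu^3$, and $o=o'$ gives $\lambda^3=\nu^2$. So $\nu=1$, and the cube root of unity $\lambda$ is absorbed by an automorphism of $L$.
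\end{proof}

Let $\sY$ be the 16-dimensional space of triples $(f,a,o)$ with $a\in Q_f$ and $o\in A^*$. Let $\psi\colon\sS\to\sY$ be the natural map.

\begin{lemma}\label{hyp}
At a general point of each component of $\mathcal H$ we have $\dim\ker d\psi\le2$.
\end{lemma}
\begin{proof}
Take a first order deformation with $f$ and $a$ constant. The three quadrics $q_i$ through the twisted cubic remain in $\ker a$, so they restrict to $\phi(q_i)x^3$. They have a syzygy $\sum l_iq_i=0$ with independent linear forms $l_i$. Hence $\phi(q_i)=0$, and the deformation is tangent to $\mathcal H$. By generic smoothness it suffices to bound the general fibers of $\psi|_{\mathcal H}$.

So let $C\colon Y^2=F(h)$ be a general hyperelliptic curve. Write
\[x^3=(G+HY)(dh/Y)^2,\qquad G^2-H^2F=cW^3,\]
where $G$ and $H$ are binary forms of degrees 6 and 1, $c\in\CC^*$, and the quartic $W$ defines the image of $Z$ in $\PP^1$. Since $Z$ embeds in $\PP^1$, it contains no fiber of $C\to\PP^1$. If it contains a Weierstrass point, then $x^3$ has order 3 there, so $H$ vanishes there and $G$ vanishes doubly. Moving this point to infinity gives $F=G_1^2-W_1^3$ with $\deg G_1\le4$ and $\deg W_1=3$. Such curves have at most $9-3=6$ moduli, so they are not general. Hence $Z$ is disjoint from its conjugate, and $Y$, $G$ and $H=-G/Y$ are units on $Z$.

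Now fix $(f,a,o)$. Since $H\ne0$, the space $\ker a$ is the net of the twisted cubic. So we may fix $h$ and $W$, and scale $Y$ so that $Yy_*/dh$ is a fixed cubic. On $Z$, the element $a$ determines $W/s$. Then $o$ determines $x^3/(W^3y_*^2)$, hence $G/c$, and the identity $\tau(k)=\Res(ky_*/os)$ determines $Y$. Thus $H/c$ is fixed, and so is $G/c$ modulo $W$. For given $c$, the congruence $G^2\equiv cW^3$ determines $G$ modulo $H^2$ up to sign. Two parameters remain, namely $c$ and the coefficient of $H^2W$ in $G$.
\end{proof}

Let $\sO_\Sigma$ denote the coherent sheaf $E/\partial(aN)$ on $\sS$. Modulo $\partial(aN)$ the differential of $\Phi$ does not involve $dg$, so it induces a map $\psi^*\sT_\sY\to\sO_\Sigma$. By \eqref{theta}, the tangent vector $\delta f=\delta a=0$, $\delta o=ho$ is sent to
\begin{equation}\label{obstruction}
\phi\cdot\partial_{23}h_2\in\sO_\Sigma .
\end{equation}

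\begin{theorem}\label{structure}
On the part of $\sS$ which lies over the smooth locus of $\sQ$ there is an exact sequence
\[0\to\sO^2\to\sT_\sS\xrightarrow{d\psi}\psi^*\sT_\sY\to\sO_\Sigma\to0 ,\]
and the support of $\sO_\Sigma$ has codimension at least $2$. The derivatives of $g$ along the two vector fields are $\bar am^{(0)}$ and $\bar am^{(1)}$.
\end{theorem}
\begin{proof}
By (A2) and (E2), each $\Sigma(a)$ has length at most 2. By (E3) and Lemma \ref{pointwise}, the elements \eqref{obstruction} generate $\sO_\Sigma$. So \eqref{Phi} gives a surjection $\coker d\psi\to\sO_\Sigma$.

Away from $\mathcal H$, Lemma \ref{kernel} gives $N=\ker T+\bar aE$. As $\partial(a\bar aE)=0$, the map
\[\ker T\to E,\qquad g\mapsto\partial(ag)\]
has cokernel $\sO_\Sigma$. Hence the derivative of $\Phi$ with respect to $(o,g)$ is onto. So at these points the zero scheme of $\Phi$ is smooth over $\sQ$, of dimension $16+8-6=18$. By Lemma \ref{mono}, $\sS\setminus\mathcal H$ is \'etale over this zero scheme. It follows that $\coker d\psi=\sO_\Sigma$ away from $\mathcal H$. By Lemma \ref{dimQ} it also follows that $\sO_\Sigma$ is supported in codimension $\geq2$.

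If in addition $\Sigma(a)=\emptyset$, then $\partial(ag)=0$ means that $g=\bar am$ for a unique $m\in E$. By Lemma \ref{kernel}, $\ker d\psi$ has the stated basis outside a subset of codimension 2. This sheaf is reflexive, so it is free on that basis everywhere.

Thus $\coker d\psi$ has projective dimension at most 2, and its associated points have codimension at most 2. By Lemma \ref{hyp} it vanishes at the generic points of $\mathcal H$. So the kernel of $\coker d\psi\to\sO_\Sigma$ is supported in codimension $\ge3$, and therefore vanishes.
\end{proof}

\section{The Fano scheme of lines}\label{fano}

Let $F_f\subset N\otimes B_1$ be defined by the twelve equations $\bq(a)=0$ in $A\otimes B_2$, and let $\sF\to\mathbb A^4$ be the family of all $F_f$. Its points are parametrized lines $t\mapsto a_t$. The coordinates of Notation \ref{coords} are now linear forms in $t$.

\begin{definition}
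A line $a\in F_f$ is \emph{admissible} if $a_t$ satisfies (A1) and (A2) for all $t\neq0$. We write $\Sigma\subset\Spec E\times\PP^1$ for the scheme defined by $\partial(aN)$.
\end{definition}

Condition (A1) says that the entries of each column span $B_1$. In this section $a$ is always admissible.

\subsection{The scheme $\Sigma$}

\begin{lemma}\label{nostar}
The projection $\Sigma\to\Spec E$ is a closed embedding, and its image contains no star.
\end{lemma}
\begin{proof}
Suppose $a(p,u)=(\partial a)(p,u)=0$. Then the component of $\bq(a)$ belonging to three roots $p,u,v$ equals
\begin{equation}\label{product}
\frac{a(v,p)-a(u,p)}{v-u}\cdot\frac{a(v,u)-a(p,u)}{v-p}.
\end{equation}
This holds over any $\CC$-algebra. Indeed, regard $p,u,v$ and the coefficients of $a$ as indeterminates. The two conditions eliminate two coefficients, so we may invert the differences of the roots, and then the formula is clear from \eqref{q}. At a closed point, the two factors vanish as functions of $v$ exactly when the columns at $p$ and $u$ vanish.

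Suppose $\{p,u\}\times\PP^1\subset\Sigma$. By (A1) the first factor is an injective linear map from $\CC^2$ to the two-dimensional algebra $\CC[v]/(f/(v-p)(v-u))$. So it takes the value 1, and there the second factor vanishes. This contradicts (A1). The equations of $\Sigma$ are linear in $t$, so the first claim follows.

Suppose that $\Sigma$ contains the star of $p$. In suitable coordinates on $\PP^1$ we have $a(u,p)=\lambda(u)(t_1-\vartheta(u)t_0)$ with $\lambda,\vartheta\in\CC[u]/(f_p)$. By (A2), $\vartheta$ embeds the star, so its divided difference is a unit. Evaluate \eqref{product} at $t=(1,\vartheta(u))$, and let $c(u,v)$ be the second factor. Then $\lambda(v)c(u,v)=0$ in the splitting algebra of $f_p$, which is free over $\CC[v]/(f_p)$. By (A1), $\lambda$ generates an ideal of dimension $\ge2$. This ideal contains $v-p'$ for some root $p'$ of $f_p$. So $c$ is a multiple of $f_p(v)/(v-p')$, and $c(p',v)=0$. This contradicts (A1) at $p'$.
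\end{proof}

We now regard $\Sigma$ as a subscheme of $\Spec E$ with a map to $\PP^1$. By (A2), this map embeds the intersection of $\Sigma$ with each star. Below, $\pi$ denotes a non-zero linear form vanishing at a chosen point $t$, and $\zeta$ denotes a root of $\zeta^2-\zeta+1$.

\begin{lemma}\label{shapes}
\begin{enumerate}
\item[(a)] In type $(2,1,1)$ the forms $w_0,w_1$ are independent, so $\{0,0\}\notin\Sigma$.
\item[(b)] In type $(3,1)$ we can choose $t$ with $\alpha_0=\pi$, $\alpha_1(t)=1$ and $\beta_0(t)=\zeta$. In particular $\{0,0\}\notin\Sigma$. If $\kappa_0$ and $\delta_0$ have a common zero, then $\kappa_0=0$, $\delta_0=d\pi\ne0$ and $\delta_1(t)=\mu d$, where $\mu^2+\zeta(1-\mu)=0$.
\item[(c)] In type $(4)$, either
\begin{enumerate}
\item[(i)] $\alpha_0,\alpha_1$ are independent and $\Sigma=\emptyset$,
\end{enumerate}
or $\alpha_0,\alpha_1,\beta_0$ vanish at a point $t$ with $\alpha_2(t)=1$, and one of the following holds:
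\begin{enumerate}
\item[(ii)] $\alpha_0=\pi$, $\gamma_0(t)=1\pm\sqrt{-1}$ and $\beta_1(t)=2-\gamma_0(t)$;
\item[(iii)] $\alpha_0=0$, $\alpha_1=\pi$, $\beta_0=\zeta\pi$, $\gamma_0(t)=2\zeta$ and $\beta_1(t)=4-2\zeta$.
\end{enumerate}
\end{enumerate}
\end{lemma}
\begin{proof}
(a) At a common zero of $w_0,w_1$, the quadrics $q_3,q_4$ make the first column vanish.

(b) At a common zero of $\alpha_0,\alpha_1$, the quadrics $q_4,q_1$ make the first column vanish. So these forms are independent, and $q_4$ gives $\beta_0(t)$. At a common zero of $\kappa_0,\delta_0$, the quadrics $q_1,q_2$ and (A1) force $\alpha_0=\kappa_1=0$. Then $q_1$ modulo $\pi^2$ gives $\kappa_0=0$. So $\delta_0=d\pi\ne0$ by Lemma \ref{nostar}, and $\kappa_1=-d^2\pi$. Evaluating $q_2/\pi$ and $q_3$ at $t$ gives the equation for $\mu$.

(c) If $\alpha_0(t)=0$, then by $q_1$ the conditions $\alpha_1(t)=0$ and $\alpha_1(t)=\beta_0(t)$ are equivalent. Suppose they hold. By (A1) we can scale $t$ so that $\alpha_2(t)=1$, and $q_3$ gives $\beta_1=\gamma_0-\gamma_0^2$ at $t$. If $\alpha_0\ne0$, then $q_1$ modulo $\pi^2$ gives (ii). If $\alpha_0=0$, then $\beta_0=\zeta\alpha_1$, which is non-zero by Lemma \ref{nostar}, and $q_2$ gives (iii).
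\end{proof}

\begin{proposition}\label{independent}
The map $A\to H^0(\sO_\Sigma)$, $h\mapsto\partial_{23}h_2$, is onto.
\end{proposition}
\begin{proof}
A line in the plane of (E3) is a pencil of binary quadrics. If the pencil has a base point, its intersection with $\Spec E$ is a star or empty. Otherwise it defines a double cover of $\PP^1$ under which this intersection pulls back to a subscheme of $Z$, so the intersection has length $\le2$. By Lemma \ref{nostar}, every line meets $\Sigma$ in length $\le2$. So it suffices to show that $\Sigma$ has length at most 3. By (E2) the length is at most 4, and we assume equality.

\smallskip\emph{Types $(1,1,1,1)$ and $(2,1,1)$.} By Lemmas \ref{nostar} and \ref{shapes}(a) there are simple roots $p,p'$ such that $\Sigma$ consists of the edges $\{u,p\}$ and $\{u,p'\}$ over $D=\CC[u]/(f/(u-p)(u-p'))$. Write
\[b(u,p)=\lambda\ell,\qquad b(p,u)=\mu\ell,\qquad b(p,p')=c,\]
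where $\ell\in D\otimes B_1$ defines the map to $\PP^1$ and $\lambda,\mu\in D$ have no common zero. Use primes for $p'$. By \eqref{q},
\begin{equation}\label{cycle}
\lambda\lambda'\ell\ell'+\mu\ell c+\mu'\ell'c'=0 .
\end{equation}
If $c'=0$, then $\lambda$ is a unit by (A1). So $\lambda'\ell'\in Dc$, and the column $(\lambda'\ell',c)$ vanishes at a zero of $c$. Thus $c'\neq0$, and likewise $c\ne0$.

Evaluate \eqref{cycle} at the $D$-valued zero of $\ell$. By (A2), $\ell'$ becomes a unit and $c'$ remains non-zero. So $\mu'$ is not a unit, and likewise $\mu$ is not. By \eqref{cycle} they have no common zero. Hence $D$ is reduced, and $\mu=0\neq\mu'$ at one of its points $u$. The same argument with the two pairs of roots exchanged gives $b(u,p)b(u,p')=0$. Then \eqref{cycle} has exactly one non-zero term at $u$, a contradiction.

\smallskip\emph{Type $(2,2)$.} Suppose $\{0,0\}\in\Sigma$. As $\Sigma$ contains no star, its part at $\{0,1\}$ has length $\le2$, so all three edges occur. By $q_1$ and (A2), $u_{00}'$ vanishes at two distinct points of $\PP^1$, and so does $u_{00}$. Then both are zero, contradicting Lemma \ref{nostar}. The edge $\{1,1\}$ is treated in the same way. So $\Sigma$ is the whole component at $\{0,1\}$. We may then assume that $u$ is a unit times the form defining $\Sigma\to\PP^1$. At the image point, $u_{00}=u_{00}'=0$ and, by (A2), $u_{10}u_{01}\neq0$. Now $q_1,q_2$ give $w_0=w_1=0$ there, so $\{0,0\}\in\Sigma$ after all.

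\smallskip\emph{Type $(3,1)$.} By Lemma \ref{shapes}(b), $\Sigma$ lies in the star of $1$.

\smallskip\emph{Type $(4)$.} The algebra $E$ is graded, with Hilbert function $(1,1,2,1,1)$. For $v=e_0+e_1$ and $w=e_0e_1$ we have $v^3=2vw$ and $v^4\neq0$. In case (ii), the equation $a+\bar a=0$ says that $\pi$ has order $\ge2$. Then $\partial a$ has initial form $(1-\gamma_0(t))v$, and $E/(v)$ has length 2. In case (iii), $\partial a=0$ gives $\pi=(\zeta-2)v+\cdots$. Then $a+\bar a$ has initial form
\[-3v^2+(1+2\zeta)(v^2-2w)+2(4-2\zeta)w .\]
Its product with $v$ is $(1-2\zeta)v^3\ne0$. So it generates an ideal of dimension 3, and $\Sigma$ has length at most 3.
\end{proof}

\subsection{Smoothness}

\begin{theorem}\label{smoothF}
The scheme $\sF$ is smooth of dimension $16$ at every admissible line. The map $\sF\to\mathbb A^4$ is smooth there, except in case {\rm(ii)} of type $(4)$, where the tangent space of $F_f$ has dimension $13$.
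\end{theorem}
\begin{proof}
A relation among the differentials of the twelve equations of $F_f$ is a quadruple of functionals $\Lambda_n\in B_2^\vee$. For $\ell\in B_1$ write $\Lambda\ell\in B_1^\vee$ for the contraction. Then each coordinate $v$ gives an equation
\[\langle v\rangle\colon\qquad\sum_n\Lambda_n\frac{\partial q_n}{\partial v}=0 .\]
Note that $\Lambda\pi=0$ if and only if $\Lambda$ is a multiple of the evaluation $\ev_t$. By Lemma \ref{nostar}, the two forms belonging to an edge are never both zero.

\medskip\noindent\emph{Type $(1,1,1,1)$.} Let $\Lambda_l$ belong to $\bq(a)_l$. The equations are
\begin{equation}\label{mult}
\Lambda_lb_{ik}+\Lambda_kb_{il}=0\qquad(i,k,l\text{ distinct}).
\end{equation}
We first exclude the following configuration: a non-empty proper subset $K\subset\{0,1,2,3\}$, and points $t_l$ for $l\notin K$, such that $b_{ik}(t_l)=0$ whenever $k\in K$ and $i\ne k,l$. If $|K|=3$, this violates (A2). If $|K|=2$, the edge $K$ lies in $\Sigma$ over both points, so they coincide and a column vanishes there. If $|K|=1$, any two entries of a column are dependent, which violates (A1).

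Take a non-zero relation, and suppose that some $\Lambda_k$ is degenerate, say a multiple of $\ev_t$. Let $K$ be the set of all $k$ with $\Lambda_k\in\CC\ev_t$. If $K$ is proper, applying \eqref{mult} to $\pi$ gives the excluded configuration with $t_l=\Lambda_l\pi$. So $\Lambda_l=c_l\ev_t$ for all $l$. If all $c_l\ne0$, then \eqref{mult} gives $a_t=0$. Otherwise $K=\{k:c_k=0\}$ and $t_l=t$ give the excluded configuration.

So all $\Lambda_l$ are non-degenerate. A symplectic form on $B_1$ turns them into invertible traceless matrices $J_l$. The substitution $b_{ij}\mapsto\lambda_i\lambda_j^2b_{ij}$, $J_l\mapsto\lambda_l^2J_l$ preserves all equations, so we may assume $J_l^2=1$. Using the Pauli matrices we view the $J_l$ as unit vectors in $\CC^3$. Let $\Delta_i=(-1)^i\det(J_j,J_k,J_l)$ with $j<k<l$.

The row $(b_{ij})_j\in B_1^3$ is non-zero, since $\Sigma$ contains no star. By \eqref{mult} it lies in the kernel of the symmetric matrix
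\[\begin{pmatrix}0&\Lambda_l&\Lambda_k\\ \Lambda_l&0&\Lambda_j\\ \Lambda_k&\Lambda_j&0\end{pmatrix}.\]
With $P=J_jJ_lJ_k$, the determinant of this matrix is
\[D_i=\det(P+P^{-1})=-(\tr P)^2-4=4(\Delta_i^2-1).\]
So $\Delta_i^2=1$. The adjugate matrix is a multiple of the square of the row. Hence, as a function of the $\Lambda_l$, the differential $dD_i$ is a multiple of $\sum_{l\ne i}d\Lambda_l(b_{ij}b_{ik})$. These four expressions add up to $\sum_ld\Lambda_l(\bq(a)_l)=0$. So the $d\Delta_i$ are linearly dependent on the product of the four unit spheres.

By Cramer's rule we can change the signs of the $J_l$ so that $\sum J_l=0$. Then $J_0+J_1$, $J_0+J_2$, $J_0+J_3$ is an orthogonal basis. In the corresponding orthonormal basis the $J_l$ are the vectors $(\pm x,\pm y,\pm z)$ with an even number of minus signs, and $16x^2y^2z^2=\Delta_i^2=1$. Let $\sum c_i\,d\Delta_i=0$ with $c\ne0$. The function $\sum c_i\Delta_i$ is the determinant of the $4\times4$ matrix with rows $(c_l,J_l)$. Its gradient with respect to $J_l$ must be a multiple $\mu_lJ_l$. These gradients are not all zero, because $c\neq0$ and the $J_l$ span. By Laplace expansion, $\sum\mu_lJ_lJ_l^{\mathsf T}$ is a scalar matrix. The off-diagonal entries show that the $\mu_l$ are equal. The diagonal entries then give $x^2=y^2=z^2=1/3$. Since $16/27\ne1$, this is a contradiction.

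\medskip\noindent\emph{Type $(2,1,1)$.} By $\langle v_1\rangle,\langle v_1'\rangle$ we have $\Lambda_2c=\Lambda_2c'=0$. If $\Lambda_2\neq0$, then $\Lambda_2=\ev_t$ with $c(t)=c'(t)=0$. In this case the quadrics and (A1) give $u_0=u_0'=0$ and $u_1'w_0\ne0$ at $t$. So in all cases $\langle u_1\rangle,\langle u_1'\rangle$ give $\Lambda_3w_0=\Lambda_4w_0=0$. Applying $\langle v_0\rangle,\langle v_0'\rangle,\langle u_0\rangle$ to $w_0$ we get
\[\Lambda_1(w_0c)=\Lambda_1(w_0c')=0,\qquad\Lambda_1(w_0u_0')+\Lambda_2(w_0u_1')=0 .\]
If $\Lambda_2\ne0$, the first two equations say $\Lambda_1(w_0\pi)=0$, contradicting the third. So $\Lambda_2=0$. Now $\langle c\rangle,\langle c'\rangle$ give $\Lambda_1v_0=\Lambda_1v_0'=0$. If $\Lambda_1\ne0$, then $\Lambda_1=\ev_t$ with $w_0(t)\neq0$. So $c,c',u_0',v_0'$ vanish at $t$, violating (A2). Hence $\Lambda_1=0$. Finally $\langle u_0\rangle,\langle u_0'\rangle$ show that $\Lambda_3,\Lambda_4$ also kill $w_1$, so they vanish.

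\medskip\noindent\emph{Type $(2,2)$.} By $\langle u_{11}\rangle,\langle u_{01}\rangle$ we have $\Lambda_2w_0=\Lambda_2w_1=0$, and likewise $\Lambda_2'w_0'=0$. Suppose $\Lambda_2=\ev_t\ne0$. At $t$ we have $u_{00}'=0$ by $q_1$, then $u_{10}'u_{00}\ne0$ by (A1) and (A2), and $w_0'\ne0$ by $q_1'$. The equation $\langle u_{10}'\rangle$ gives $\Lambda_1'w_0'=0$. Applying $\langle u_{10}\rangle,\langle u_{00}\rangle$ to $w_0'$ gives $\Lambda_1(w_0'\pi)=0$. Then $\langle u_{00}'\rangle$ gives $\Lambda_2(w_0'u_{10}')=0$, a contradiction. So $\Lambda_2=0$, and likewise $\Lambda_2'=0$.

Now $\langle u_{10}\rangle,\langle w_0\rangle,\langle w_1\rangle$ say that $\Lambda_1$ kills $w_0,u_{10},u_{00}$. At a common zero of these forms, $q_1$ and $q_1'$ give $u_{00}'=w_0'u_{10}'=0$, violating (A1). So $\Lambda_1=0$, and likewise $\Lambda_1'=0$.

\medskip\noindent\emph{Type $(3,1)$.} We use Lemma \ref{shapes}(b). By $\langle\beta_2\rangle,\langle\delta_2\rangle$, the functional $\Lambda_3$ kills $\kappa_0$ and $\delta_0$. If $\Lambda_3\neq0$, we may take $\Lambda_3=\ev_t$. Then $\langle\kappa_2\rangle,\langle\delta_1\rangle$ give $\zeta=2\mu$, so $\zeta\in\{0,4\}$, which is false. So $\Lambda_3=0$. Now $\langle\kappa_2\rangle,\langle\beta_1\rangle,\langle\alpha_2\rangle,\langle\delta_1\rangle$ show that $\Lambda_4\pi=0$ and that $\Lambda_2$ kills $\pi,\kappa_0,\delta_0$. If $\Lambda_2\ne0$, then $\langle\kappa_1\rangle,\langle\delta_0\rangle$ give $\mu=2$, so $\zeta=4$. Hence $\Lambda_2=0$. Then $\langle\kappa_1\rangle,\langle\kappa_0\rangle$ give $\Lambda_1=0$, and $\langle\alpha_1\rangle$ gives $\Lambda_4=0$.

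\medskip\noindent\emph{Type $(4)$, case} (i). The equations $\langle\gamma_3\rangle,\langle\beta_3\rangle,\langle\gamma_2\rangle$ show that $\Lambda_4$ kills $\alpha_0$ and $\alpha_1-\beta_0$, so $\Lambda_4=0$. In turn, $\Lambda_3$ kills $\alpha_0,\alpha_1$ by $\langle\beta_3\rangle,\langle\beta_2\rangle$. So does $\Lambda_2$ by $\langle\alpha_3\rangle,\langle\beta_1\rangle,\langle\alpha_2\rangle$, and so does $\Lambda_1$ by $\langle\beta_1\rangle,\langle\alpha_1\rangle,\langle\beta_0\rangle$. Thus all vanish.

\smallskip\noindent\emph{Case} (iii). By $\langle\beta_3\rangle$, $\Lambda_4$ is a multiple of $\ev_t$. Eliminating $\Lambda_3\pi$ from $\langle\alpha_3\rangle,\langle\beta_2\rangle$ gives $(10-6\zeta)\Lambda_4=0$. So $\Lambda_4=0$ and $\Lambda_3\pi=0$. Then $\langle\beta_1\rangle$ gives $\Lambda_3=0$, and $\langle\alpha_2\rangle$ gives $\Lambda_2\pi=0$. Put $\ell=2\alpha_2-\beta_1-\gamma_0$, so that $\ell(t)=-2$. Applying $\langle\alpha_0\rangle$ to $\pi$ gives $\Lambda_1(\pi\ell)=0$. Applying $\langle\beta_0\rangle$ to $\ell$ then gives $\Lambda_2=0$. The same two equations now show that $\Lambda_1$ kills $\ell$ and $\pi$, so $\Lambda_1=0$.

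\smallskip\noindent\emph{Case} (ii). By $\langle\gamma_3\rangle,\langle\beta_3\rangle$ we have $\Lambda_4\pi=\Lambda_3\pi=0$, and $\langle\beta_2\rangle$ gives $(3\gamma_0(t)-4)\Lambda_4=0$. So $\Lambda_4=0$, and $\Lambda_2\pi=0$ by $\langle\alpha_3\rangle$. The combination $\langle\alpha_2\rangle+2\langle\beta_1\rangle$ gives $(4-2\gamma_0(t))\Lambda_3=0$. So $\Lambda_3=0$, then $\Lambda_1\pi=0$ by $\langle\beta_1\rangle$, and $\Lambda_2=0$ by $\langle\beta_0\rangle$. Exactly one relation remains, namely $\Lambda_1=\ev_t$. It is the value of $\bq(a_t)$ at $e_0=0$.

We show that this relation disappears when $f$ varies. Keep the polynomial $a_t$ and take $f=e^4+\varepsilon e^2$ with $\varepsilon^2=0$. As $a_t$ has order 2, formula \eqref{q} expresses $\bq(a_t)_0$ as a symmetric polynomial in $e_1,e_2,e_3$ of the form $c\,\sigma_1^2+c'\sigma_2+\text{higher terms}$, where the $\sigma_i$ are the elementary symmetric functions. Evaluating the quadratic part at $(1,0,0)$ gives $c=\alpha_2(t)^2=1$. In $\widehat A$ we have
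\[\sigma_1=-e_0,\qquad\sigma_2=e_0^2+\varepsilon,\qquad\sigma_3=-e_0^3-\varepsilon e_0.\]
Vanishing for $\varepsilon=0$ gives $c'=-1$. So the value at $e_0=0$ is $-\varepsilon\neq0$, and the twelve equations have independent differentials on the total space.
\end{proof}

\subsection{Irreducibility}

Numerical evidence for the next statement is reported in \cite[Section 5]{SS1}.

\begin{proposition}\label{irreducibleF}
For separable $f$ the admissible lines form an irreducible open subset of $F_f$, and $\Sigma=\emptyset$ for the general one.
\end{proposition}
\begin{proof}
This set is open, and of pure dimension 12 by Theorem \ref{smoothF}.

Suppose $b_{01}=0$. Then $b_{10}\ne0$ divides $b_{20}b_{21}$ and $b_{30}b_{31}$. By (A1), up to exchanging 2 and 3, we have $b_{21}=\lambda b_{10}$ and $b_{30}=\mu b_{10}$. Hence $b_{12}=-\lambda b_{20}$ and $b_{13}=-\mu b_{31}$. This accounts for 8 parameters. As $b_{21},b_{31}$ are independent, $\bq(a)_0$ leaves one parameter for $(b_{23},b_{32})$, and $\bq(a)_1$ leaves at most two for $(b_{02},b_{03})$. The total is 11. So all $b_{ij}$ are non-zero at the general point of every component.

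The three terms of $\bq(a)_l$ are dependent, so some $\Lambda_l\in\PP(B_2^\vee)=\PP^2$ annihilates them. Let $G\subset(\PP^1)^{12}\times(\PP^2)^4$ be the set of all $([b_{ij}],\Lambda_l)$ with $\Lambda_l(b_{ij}b_{ik})=0$. Suppose that on a component exactly $n$ of the four triples of terms are proportional. Then the choice of the $\Lambda_l$ adds $n$ parameters. Over a point of $G$ the twelve scale factors of the $b_{ij}$ satisfy $8-n$ independent conditions. So the component gives a subset of $G$ of dimension at least $12+n-(4+n)=8$.

We claim that such a subset dominates $(\PP^2)^4$. The fiber of $G\to(\PP^2)^4$ is a product of four subsets $G_i\subset(\PP^1)^3$, where $G_i$ depends on the triple $\Lambda_j,\Lambda_k,\Lambda_l$. A non-degenerate $\Lambda$ imposes the graph of an involution of $\PP^1$. A degenerate $\Lambda=\ev_t$ requires one of two points to be $t$. It follows that $\dim G_i\le1$, with equality only in these cases, each of codimension $\geq3$:
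\begin{itemize}
\item the triple consists of the three involutions of a Klein four-group;
\item exactly two are degenerate, and their points are equal or exchanged by the third;
\item all three are degenerate, and two of their points are equal.
\end{itemize}
Suppose at least three of the $G_i$ are infinite. Two involutions in a Klein group determine the third, so some $\Lambda_l$ is degenerate. By the list, at least three are, and one more condition holds. This has codimension $\ge4$. If all four $G_i$ are infinite, two of the three points are equal, and either the third is equal to them or the fourth functional is special. This has codimension $\geq5$. So the preimage of a proper closed subset of $(\PP^2)^4$ has dimension at most 7, which proves the claim.

Over a general point, $G_i$ consists of the two fixed points of a product of three involutions. In the vector notation of the previous proof, its discriminant is
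\[\det(J_j,J_k,J_l)^2-(J_j\cdot J_j)(J_k\cdot J_k)(J_l\cdot J_l).\]
This is a generically non-degenerate quadratic form in each $J$. If it were reducible, it would have a factor involving only one $J$. By rotation invariance this factor would be $J\cdot J$, which does not divide the determinant. So the four discriminants are distinct irreducible polynomials, and $G$ has a unique dominant component, with Galois group $(\ZZ/2\ZZ)^4$.

The Galois group moves each row separately. So at the generic point, entries of different rows are not proportional. Hence $n=0$ and $\Sigma=\emptyset$. The scale factors then form a coset of the group of all $(c_{ij})$ for which $\nu_l=c_{ij}c_{ik}$ depends only on $l$. With $p_i=\prod_jc_{ij}$, this group is $\{p_i^2=\nu_j\nu_k\nu_l\}\subset(\CC^*)^8$. It is connected, because the four monomials are independent modulo squares. So there is only one component.
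\end{proof}

\section{The moduli stack}\label{moduli}

A \emph{frame} on $X$ consists of a basis $x_0,x_1$ of $R_2$ and of data $e,y_*,\sigma$ which make every $C_t$ a framed curve. For fixed $h,y_*,\sigma$, the residue $\Res(hy_*^3/\sigma^2x)$ is a regular function of $t\in\CC^2\setminus0$, homogeneous of degree 0, hence constant. So frames exist by Proposition \ref{curvilinear}. Framed surfaces form a space $\widetilde\sM$ which is smooth and surjective over $\sM$, of relative dimension 12.

A framed surface gives a morphism $\CC^2\setminus0\to\sS$. Replacing $t$ by $\lambda t$ divides $s$ by $\lambda$. So $f$ and $o$ are constant, while $a\in N\otimes B_1$ and $g\in N\otimes B_2$. We obtain a morphism
\[\Psi=(f,a)\colon\widetilde\sM\to\sF .\]
By Lemma \ref{pointwise}, its image consists of admissible lines.

\begin{theorem}\label{main}
The morphism $\Psi$ is smooth of relative dimension $4$, and its image lies in the smooth locus of $\sF$. Over the lines with $\Sigma=\emptyset$, a framed surface is determined by its line and by $o\in A^*$.
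\end{theorem}

\begin{corollary}\label{cor1}
The stack $\sM$ is smooth and irreducible of dimension $8$. For every $X$ we have $\dim\Ext^1(\Omega_X,\sO_X)=8$ and $\Ext^2(\Omega_X,\sO_X)=0$.
\end{corollary}

\begin{corollary}\label{cor2}
Every torsion-free numerical Godeaux surface is a limit of members of the family of \cite{SS1}. It is deformation equivalent to the Barlow surface, and hence simply connected.
\end{corollary}

\begin{remark}
If $Z$ is reduced, the $a$-matrix of \cite{SS1} records the same relations \eqref{deg6} as ours. The two differ by a rescaling of the entries, which preserves (A1) and (A2). So by Theorem \ref{smoothF}, the line which \cite{SS1} attaches to a marked torsion-free surface is always a smooth point of $F_1(Q)$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a framed surface, and let $d$ be the length of $\Sigma$. By Theorem \ref{smoothF}, its line is a smooth point of $\sF$. It follows that $\sQ$ is smooth at each $(f,a_t)$, since a relation among the differentials there, composed with $\ev_t$, would give one for $\sF$. So Theorem \ref{structure} applies to all $C_t$.

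A tangent vector to $\widetilde\sM$ gives a section $v$ of the pull-back of $\sT_\sS$ to $\CC^2\setminus0$. We check that $v$ determines the tangent vector. The fiber of $(x_0,x_1)\colon\Spec R\to\CC^2$ over $t\ne0$ is the curve $\{x=1\}$ in the total space of $L^{-1}$. So if $v=0$, the deformation of $\Spec R$ is trivial outside a subset of codimension 2, compatibly with the framed bases of $R_2$ and $R_3$. Since $R$ is normal, the trivialization extends. It respects the grading, because $R_2$ and $R_3$ generate the field of fractions by Theorem \ref{CP}.

Now take a vector in $\ker d\Psi$, and write $\delta o=ho$ with $h\in A$. By Theorem \ref{structure} and \eqref{obstruction}, the function $\phi\cdot\partial_{23}h_2$ vanishes on $\Sigma$, and $\phi$ is a unit there. By Proposition \ref{independent}, $h$ lies in a subspace of dimension $4-d$.

Suppose also $h=0$. Then $v\in\ker d\psi$, and Theorem \ref{structure} gives
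\[\delta g=\bar a\,(\eta_0m^{(0)}+\eta_1m^{(1)})\]
with rational functions $\eta_0,\eta_1$ of $t$. They are regular where $\Sigma(a_t)=\emptyset$. They are homogeneous of degree $2-3=-1$, so they are determined by their polar parts. Restrict the complex
\[\sO^2\to\sT_\sS\to\psi^*\sT_\sY\]
to small discs in $\CC^2\setminus0$ which lift neighborhoods of the points of $\PP^1$ under $\Sigma$. The polar parts of $\eta$ are the classes of $v$ in the middle homology. On $\sS$ the complex is exact in codimension 1, so its determinant is a unit. Hence on each disc the middle homology has the same length as the cokernel. These lengths add up to $d$, and we obtain
\[\dim\ker d\Psi\le(4-d)+d=4 .\]
So the tangent space of $\widetilde\sM$ has dimension at most $16+4$. By \eqref{RR}, $\widetilde\sM$ has dimension at least $8+12$ at each point. Hence $\widetilde\sM$ is smooth of dimension 20, and $d\Psi$ is onto.

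For the last claim, let $U\subset\sS$ be the open set where $\sQ$ is smooth and $\Sigma(a)=\emptyset$. By Theorem \ref{structure}, $\psi$ is smooth on $U$. So $U\times_\sY U$ is smooth, and the locus where the first curve is hyperelliptic has codimension 2. Outside this locus, \eqref{Phi} and Lemma \ref{kernel} give
\[g'-g=\bar a\,(\eta_0m^{(0)}+\eta_1m^{(1)})\]
with regular functions $\eta_0,\eta_1$. These extend to all of $U\times_\sY U$. For two framed surfaces with the same $(f,a,o)$ and $\Sigma=\emptyset$, they become regular functions of degree $-1$ on $\CC^2\setminus0$, so they vanish. By Lemma \ref{mono}, the framed curves $C_t$ and $C_t'$ are isomorphic for general $t$. So the subrings generated by $R_2$ and $R_3$ agree. The canonical rings are their normalizations, so the framed surfaces are isomorphic.
\end{proof}

\begin{proof}[Proof of the corollaries]
As $\widetilde\sM$ is smooth of dimension 20, the stack $\sM$ is smooth of dimension 8. Its tangent space at $X$ is $\Ext^1(\Omega_X,\sO_X)$, so $\Ext^2(\Omega_X,\sO_X)=0$ by \eqref{RR}.

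The image of $\Psi$ is open in $\sF$. By Theorem \ref{smoothF}, it is smooth over $\mathbb A^4$ outside a subset of dimension at most $1+13$. So the lines with separable $f$ are dense in it. By Proposition \ref{irreducibleF}, the image is irreducible and its general line has $\Sigma=\emptyset$. By Theorem \ref{main}, a dense open subset of $\widetilde\sM$ therefore injects into an irreducible 20-dimensional variety of triples $(f,a,o)$. So $\widetilde\sM$ and $\sM$ are irreducible.

The 8-dimensional family of \cite{SS1} is then dense in $\sM$. By simultaneous resolution, all minimal models are deformation equivalent to the Barlow surface, which is simply connected (\cite{Ba}).
\end{proof}

\section{Summary and outlook}

We have shown that special lines and non-reduced base schemes produce neither singular points nor new components of the moduli stack of torsion-free Godeaux surfaces. Along a special line the linear equations \eqref{Phi} acquire $d$ extra solutions, but the parameter $o$ loses exactly $d$ degrees of freedom. Together with \cite{Re}, \cite{CU} and \cite{DR}, our result also shows that numerical Godeaux surfaces have exactly five deformation types, with fundamental groups $\ZZ/n\ZZ$ for $1\le n\le5$.

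Two questions remain. We have not determined which admissible lines come from surfaces with only Du Val singularities. Also, our vanishing theorem concerns canonical models. If the minimal model contains $(-2)$-curves, then the vanishing of $H^2$ of its tangent sheaf means in addition that the singular points of $X$ can be deformed independently. We do not claim this.

\end{document}
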